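\documentclass{amsart}
\usepackage{amssymb}

\title{Undecidability of quasi-convex splittings of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a hyperbolic group has a quasi-convex subgroup whose Schreier graph has more than one end. In fact, no algorithm separates the hyperbolic groups that split over a quasi-convex subgroup from those with property (T). Splitting over a quasi-convex subgroup remains undecidable for $C'(1/6)$ groups. We also construct hyperbolic groups all of whose quasi-convex hierarchies are infinite.
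\end{abstract}

\maketitle

\section{Introduction}

The number of ends of a finitely generated group was defined by H.~Freudenthal and H.~Hopf, and J.~Stallings \cite{Sta71} showed that it detects splittings over finite subgroups. To deal with other splittings, C.~Houghton \cite{Hou74} and P.~Scott \cite{Sco77} studied the \emph{number of relative ends} $e(G,H)$ of a group $G$ and a subgroup $H$, which counts the ends of a Schreier graph of the pair. If $G$ splits over $H$, then $e(G,H)\geq2$.

When $G$ is hyperbolic, the quasi-convex subgroups $H$ with $e(G,H)\geq 2$ are of particular importance. M.~Sageev \cite{Sag97} obtained from them cocompact actions on $\mathrm{CAT}(0)$ cube complexes, and they are the starting point of the work of D.~Wise \cite{Wis21} and I.~Agol \cite{Ago13} on virtually special groups.

The search for such subgroups by algorithms goes back to W.~Jaco and U.~Oertel \cite{JO84}, who showed how to decide whether a $3$-manifold is Haken. For hyperbolic groups, V.~Gerasimov \cite{Ger99} detected splittings over finite subgroups. Splittings over two-ended subgroups were detected by B.~Barrett \cite{Bar18} and, in the torsion-free case, by N.~Touikan \cite{Tou18}. For larger subgroups, A.~Vonseel proved the following:

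\begin{thm}[\cite{Von18}]\label{t_von}
There is an algorithm that, given a one-ended hyperbolic group $G$ and generators of a quasi-convex subgroup $H$, computes $e(G,H)$. \qed
\end{thm}

Later, J.~MacManus \cite{Mac22} gave another proof. He also showed how to decide whether $G$ splits over a subgroup commensurable with $H$, provided that $H$ is residually finite.

In these two results the subgroup is part of the input. The analogue of the theorems of Jaco--Oertel and Gerasimov would be an algorithm that receives only $G$, and decides whether a suitable subgroup \emph{exists}. Quasi-convex subgroups can be enumerated \cite{Kap96}, so Theorem \ref{t_von} finds a quasi-convex subgroup with $e(G,H)\geq2$ whenever there is one. Our main result shows that the absence of such a subgroup cannot be detected. One cannot even distinguish groups with a quasi-convex splitting from groups with Kazhdan's property (T), in which no subgroup at all has more than one relative end.

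\begin{thm}\label{t_main}
There is no algorithm that halts on every finite presentation of a one-ended torsion-free hyperbolic group $G$, answers ``yes'' whenever $G$ splits over a quasi-convex subgroup, and answers ``no'' whenever $G$ has property \textup{(T)}.
\end{thm}

\begin{cor}\label{c_main}
None of the following properties of a one-ended torsion-free hyperbolic group $G$ can be decided from a finite presentation:
\begin{enumerate}
\item $G$ splits over a quasi-convex subgroup;
\item some finite index subgroup of $G$ splits over a quasi-convex subgroup;
\item $e(G,H)\geq2$ for some quasi-convex subgroup $H$;
\item $G$ acts cocompactly and without a fixed point on a $\mathrm{CAT}(0)$ cube complex with quasi-convex hyperplane stabilizers;
\item the limit set of some quasi-convex subgroup separates the boundary $\partial G$.
\end{enumerate}
\end{cor}

The closest earlier results are those of I.~Belegradek and D.~Osin \cite{BO08}, who proved that properties (T) and FA are undecidable for hyperbolic groups, and of M.~Bridson and H.~Wilton \cite{BW15}, who proved the same for largeness. Both use a version of the Rips construction \cite{Rip82,OW07} to pull splittings back from an arbitrary finitely presented quotient. The resulting edge groups contain an infinite normal subgroup and have infinite index. So they are never quasi-convex, and these results do not settle any of the five problems above.

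The first problem stays undecidable among small cancellation groups. These groups are virtually special \cite{Wis04,Ago13}, so each infinite one has a finite index subgroup with a quasi-convex splitting.

\begin{thm}\label{t_sc}
There is no algorithm that halts on every finite $C'(1/6)$ presentation, answers ``yes'' whenever the group splits over a quasi-convex subgroup, and answers ``no'' whenever it has property \textup{FA}.
\end{thm}

An example shows the idea. Let $W$ be the fundamental group of a closed hyperbolic $3$-manifold $M$ that fibres over the circle, and let $N$ be the group of the fibre. Glue another space to $M$ along the fibre, so as to get a group $G=W*_NL$. The $n$-fold cyclic cover of $M$ contains $n$ copies of the fibre, and in the corresponding cover of the whole space an infinite branch leaves from each copy. The subgroup $N$ is distorted, but the groups of the cyclic covers are quasi-convex as soon as $W$ is. So the finite quotients of $W/N=\Z$ produce quasi-convex subgroups with several relative ends.

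We prove a converse. If $L$ has property (T), such subgroups exist \emph{only if} $W/N$ has a non-trivial finite quotient (Theorem \ref{t_criterion}). The reason is that a quasi-convex subgroup which virtually contains $N$ must virtually contain $W$. The Rips construction then allows $W/N$ to be any finitely presented group.

Particular choices of $W/N$ give two more results. The first shows that a separating limit set need not lead to a quasi-convex subgroup with several relative ends.

\begin{thm}\label{t_boundary}
There is a one-ended torsion-free hyperbolic group $G$ with a quasi-convex subgroup $W$ such that $\partial G\setminus\Lambda W$ has infinitely many components, although $e(G,H)\leq1$ for every quasi-convex subgroup $H$ of $G$.
\end{thm}

For the second, split a hyperbolic group over a quasi-convex subgroup, do the same with each vertex group, and continue as long as possible. We call the outcome a \emph{quasi-convex hierarchy}. The corresponding process over finite subgroups can be completed in finitely many steps, by M.~Dunwoody's accessibility theorem \cite{Dun85}. For torsion-free groups, this is still true if cyclic subgroups are allowed \cite{LT17}.

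\begin{thm}\label{t_hierarchy}
There is a finitely presented $C'(1/6)$ group all of whose quasi-convex hierarchies are infinite. There is a torsion-free hyperbolic group for which this holds even if one may pass to a finite index subgroup before each step.
\end{thm}

Section \ref{s_background} states the known results that we use. Section \ref{s_finite} shows that no algorithm separates the trivial group from the groups with a non-trivial finite quotient. Section \ref{s_amalgams} constructs the amalgams $W*_NL$, and Section \ref{s_ends} studies their relative ends. The theorems above are deduced in Section \ref{s_application}.

\section{Background}\label{s_background}

\subsection{Quasi-convexity}

Let $G$ be a hyperbolic group. A subgroup $H$ is \emph{quasi-convex} if the geodesics of a Cayley graph joining points of $H$ stay within a bounded distance of $H$. Equivalently, $H$ is finitely generated and undistorted. In this case $H$ is hyperbolic, and a subgroup of $H$ is quasi-convex in $H$ if and only if it is quasi-convex in $G$. Conjugates, finite index subgroups and finite intersections of quasi-convex subgroups are quasi-convex \cite[III.$\Gamma$]{BH99}. We write $\Lambda H\subset\partial G$ for the limit set of $H$. If $H$ is quasi-convex and of infinite index, then $\Lambda H\neq\partial G$ \cite{KS96}.

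\begin{thm}[\cite{GMRS98}]\label{t_height}
Let $H$ be a quasi-convex subgroup of a hyperbolic group. There is an integer $n$ such that $\bigcap_{i=1}^n g_iHg_i^{-1}$ is finite whenever the cosets $g_1H,\dots,g_nH$ are distinct. \qed
\end{thm}

All actions on trees are without inversions. A group \emph{splits over $H$} if it acts on a tree with no fixed vertex and one orbit of edges, and $H$ is the stabilizer of an edge. A finitely generated group that acts on a tree with no fixed vertex splits over the stabilizer of some edge: pass to the minimal subtree and collapse all orbits of edges but one. If a hyperbolic group splits over a quasi-convex subgroup, then the vertex groups are quasi-convex \cite[Proposition 1.2]{Bow98}.

\subsection{Ends and relative ends}\label{ss_ends}

Let $G$ be finitely generated and let $H$ be a subgroup. A subset $A$ of a $G$-set is \emph{almost invariant} if the symmetric difference $gA\triangle A$ is finite for every $g\in G$. The following facts are in \cite[\S1]{Sco77}.
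\begin{itemize}
\item We have $e(G,H)\geq2$ if and only if $G/H$ has an infinite almost invariant subset with infinite complement.
\item If $G$ splits over $H$, then $e(G,H)\geq2$.
\item If $H\leq G_0\leq G$ and $G_0$ has finite index in $G$, then $e(G_0,H)=e(G,H)$.
\end{itemize}

Suppose that $G$ is one-ended and hyperbolic and that $H$ is quasi-convex of infinite index. The number of components of $\partial G\setminus\Lambda H$ is the number of filtered ends of the pair \cite{Mac22}. By \cite[Lemma 2.40]{SS03}, it follows that $\Lambda H$ separates $\partial G$ if and only if $e(G,H')\geq2$ for some subgroup $H'$ of $H$.

\subsection{Fixed point properties}

A group has \emph{property FA} if each of its actions on a tree fixes a vertex. A countable group has \emph{property} (T) if each of its affine isometric actions on a real Hilbert space fixes a point. Both properties pass to quotients. Property (T) passes to finite index subgroups and implies FA \cite{BHV08}. It also forces a fixed point in every action on a finite-dimensional $\mathrm{CAT}(0)$ cube complex \cite{NR97}. The next lemma is standard.

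\begin{lem}\label{l_T}
Let a group $L$ with property \textup{(T)} act on a set $Y$. Every almost invariant subset $A$ of $Y$ differs from an $L$-invariant subset by a finite set.
\end{lem}

\begin{proof}
The group $L$ acts by isometries on the affine Hilbert space $\mathbf 1_A+\ell^2(Y)$. Let $f$ be a fixed point. The set $\{y\mid f(y)>1/2\}$ is $L$-invariant. It differs from $A$ by a finite set because $f-\mathbf 1_A$ is square-summable.
\end{proof}

In particular, if $G$ has property (T), then $e(G,H)\leq 1$ for every subgroup $H$.

\subsection{Small cancellation}

We follow \cite[Chapter V]{LS77}. When we speak of subwords of relators, cyclic permutations and inverses of relators are included. A finite $C'(1/6)$ presentation defines a hyperbolic group. If no relator is a proper power, this group has cohomological dimension at most $2$, and so is torsion-free. The group acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex \cite{Wis04}. Hence \emph{it has no infinite subgroup with property} (T).

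A word is \emph{Dehn-reduced} if it is freely reduced and contains no more than half of any relator as a subword. Geodesic words are Dehn-reduced. By Greendlinger's lemma, a non-empty Dehn-reduced word is non-trivial in the group. We also use the description of bigons as ladders.

\begin{lem}[\cite{Str90}, {\cite[Theorem 9.4]{MW02}}]\label{l_bigon}
Let $p$ and $q$ be Dehn-reduced words that represent the same element of a $C'(1/6)$ group. In a reduced van Kampen diagram for $pq^{-1}$, the boundary of each face consists of a subpath of $p$, a subpath of $q$ and at most two pieces. \qed
\end{lem}

\begin{thm}[\cite{Rip82}]\label{t_rips}
Given a finite presentation of a group $Q$ with generating set $\mathcal X$, and an integer $\rho$, one can compute a finite presentation of a group $W$ with generating set $\mathcal X\sqcup\{a,b\}$ such that:
\begin{enumerate}
\item the presentation satisfies $C'(1/12)$, no relator is a proper power, and every relator has length at least $\rho$;
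\item the subgroup $N=\langle a,b\rangle$ is normal in $W$, and $W/N\cong Q$. \qed
\end{enumerate}
\end{thm}

The relators are obtained by multiplying each relator of $Q$, and each of the words $x^{\pm1}ax^{\mp1}$ and $x^{\pm1}bx^{\mp1}$ for $x\in\mathcal X$, by a word $ab^kab^{k+1}\cdots ab^l$. Condition (1) holds when the intervals $[k,l]$ are disjoint and long enough.

S.~Pride \cite{Pri83} found the first small cancellation groups with property FA. The version we need follows from the theorem of F.~Dahmani, V.~Guirardel and P.~Przytycki \cite{DGP11} that random groups have FA at every positive density, since a random presentation at sufficiently small density satisfies $C'(1/100)$.

\begin{thm}\label{t_FA}
There is a group with property \textup{FA} given by a finite $C'(1/100)$ presentation $\langle y,z\mid\mathcal R\rangle$ in which no relator is a proper power and every relator has length at least $100$. \qed
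\end{thm}

Finally we need small cancellation over free products, where length is measured in syllables.

\begin{thm}\label{t_freeprod}
Let $P$ be a quotient of $\Phi*\Z$, where $\Phi$ is a finite group, by finitely many relators that satisfy $C'(1/6)$ over the free product. Then $\Phi$ embeds in $P$, and $P$ is residually finite. \qed
\end{thm}

The embedding is in \cite[V.9]{LS77}. The group $P$ is hyperbolic \cite{Pan99} and acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex \cite{MS17}, so it is residually finite by \cite{Ago13}.

\subsection{Relative hyperbolicity}

By a theorem of I.~Kapovich \cite{Kap99}, every non-elementary torsion-free hyperbolic group $K$ contains a malnormal quasi-convex free subgroup $F$ of rank two. The group $K$ is then hyperbolic relative to $F$ \cite[Theorem 7.11]{Bow12}, and the Dehn filling theorem applies.

\begin{thm}\label{t_filling}
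With $K$ and $F$ as above, there is a finite set $\mathcal F\subset F\setminus\{1\}$ such that the following holds for every normal subgroup $M$ of $F$ disjoint from $\mathcal F$.
\begin{enumerate}
\item The natural map $F/M\to K/\ncl M$ is injective, and $K/\ncl M$ is hyperbolic relative to $F/M$ \textup{\cite[Theorem 1.1]{Osi07}}.
\item $\operatorname{cd}(K/\ncl M)\leq\max\{\operatorname{cd}K,\ \operatorname{cd}F+1,\ \operatorname{cd}(F/M)\}$, where $\operatorname{cd}$ denotes cohomological dimension \textup{\cite{PS24}}. \qed
\end{enumerate}
\end{thm}

\begin{thm}\label{t_combination}
Let $L$ be a finitely generated group, hyperbolic relative to a finitely generated subgroup $N$. Let $W$ be a hyperbolic group containing $N$. Then $W*_NL$ is hyperbolic and $W$ is quasi-convex in it. \qed
\end{thm}

Indeed, $W*_NL$ is hyperbolic relative to $W$ by \cite[Theorem 0.1(2)]{Dah03}. A group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic, and peripheral subgroups are undistorted \cite[Corollary 2.41 and Lemma 5.4]{Osi06}. Note that $N$ is allowed to be distorted in $W$.

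\section{Finite quotients}\label{s_finite}

Our source of undecidability is the following statement. It contains both the undecidability of the triviality problem and the main theorem of \cite{BW15}.

\begin{prop}\label{p_inseparable}
There is no algorithm that halts on every finite presentation of a group $Q$, answers ``yes'' whenever $Q$ has a proper subgroup of finite index, and answers ``no'' whenever $Q$ is trivial.
\end{prop}

We deduce it from a theorem of O.~Kharlampovich, A.~Myasnikov and M.~Sapir. For a similar use of their theorem, see E.~Rauzy \cite{Rau21}.

\begin{thm}[\cite{KMS17}]\label{t_KMS}
For every computable function $f$, there is a finitely presented residually finite group whose word problem cannot be solved in time $O(f(n))$. \qed
\end{thm}

The next lemma is a variant of the Encoding Theorem of \cite{BW15}, with a short proof based on Theorem \ref{t_freeprod}.

\begin{lem}\label{l_encoding}
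Given a finite presentation of a group $\Gamma$ and a word $w$ in its generators, one can compute a finite presentation of a group $Q_w$ such that:
\begin{enumerate}
\item if $w=1$ in $\Gamma$, then $Q_w$ is trivial;
\item if $w\neq1$ in some finite quotient of $\Gamma$, then $Q_w$ has a proper subgroup of finite index.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_1,\dots,x_m$ be the generators of $\Gamma$ and let $x_0$ be the empty word. For $0\leq i\leq m$ and $0\leq j\leq100$, put $n_{i,j}=3^{101i+j}$, with the single exception
\[
n_{0,100}=-(3+3^2+\dots+3^{99}).
\]
Then $\sum_jn_{0,j}=1$. Moreover, the integers $n_{i,j}$ and $n_{i,0}+n_{i,100}$ are non-zero and have pairwise distinct absolute values. Let $Q_w$ be the quotient of $\Gamma*\langle t\rangle$ by the relators
\[
r_i=x_i\,t^{n_{i,0}}\,w\,t^{n_{i,1}}\,w\cdots w\,t^{n_{i,100}},\qquad 0\leq i\leq m .
\]
If $w=1$ in $\Gamma$, then $r_0$ gives $t=1$, and the other relators give $x_i=1$. This proves (1).

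Suppose that $w\neq1$ in a finite quotient $\Phi$ of $\Gamma$. In $\Phi*\langle t\rangle$, the cyclic reduction of $r_i$ has $202$ syllables if $x_i\neq 1$ in $\Phi$. Otherwise the first and last powers of $t$ merge, and there are $200$ syllables. In both cases, a syllable $t^n$ occurs at most once in the whole family of cyclic words $r_i^{\pm1}$. So no interior syllable of a piece is a power of $t$, and a piece has at most three syllables. The relators therefore satisfy $C'(1/6)$ over the free product. By Theorem \ref{t_freeprod}, they define a non-trivial residually finite group. This group is a quotient of $Q_w$, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_inseparable}]
Suppose that such an algorithm exists. Composing it with Lemma \ref{l_encoding}, we get an algorithm that halts on every pair formed by a finite presentation of a group $\Gamma$ and a word $w$. Its maximal running time $T(n)$ on pairs of size at most $n$ is a computable non-decreasing function.

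If $\Gamma$ is residually finite, this algorithm answers ``no'' exactly when $w=1$ in $\Gamma$. For a fixed presentation of $\Gamma$ and a word of large length $n$, the pair has size at most $n^2$. So every finitely presented residually finite group has a word problem solvable in time $O(T(n^2)+n^4)$, where the last term allows for writing the pair. This contradicts Theorem \ref{t_KMS}.
\end{proof}

\section{Rips amalgams}\label{s_amalgams}

\subsection{Description of the amalgams}

\begin{defn}\label{d_amalgam}
A \emph{Rips amalgam over a group $Q$} is a torsion-free hyperbolic group $G$ with a decomposition $G=W*_NL$ such that:
\begin{enumerate}
\item $W$ has a finite $C'(1/6)$ presentation and is quasi-convex in $G$;
\item $N$ is infinite and normal in $W$, and $W/N\cong Q$;
\item $L$ is finitely generated, has property FA, and is not equal to $N$.
\end{enumerate}
It is \emph{of Kazhdan type} if $L$ has property (T).
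\end{defn}

We allow $Q$ to be trivial. In that case $W=N$ and $G=L$.

Both of our constructions follow the same pattern. We fix, once and for all, an integer $\rho\geq100$ and a finite presentation of a group $K$ whose generators include two letters $a$ and $b$. Given a finite presentation of $Q$, let $W$ and $N$ be as in Theorem \ref{t_rips}. We name the generators so that $a$ and $b$ are the only ones shared by $K$ and $W$. Let $G$ be the group defined by \emph{the union of the presentations of $K$ and $W$}. This presentation is computable from that of $Q$.

Let $F$ be the free group on $a,b$ and let $M$ be the kernel of $F\to W$, so that $F/M=N$. Let $L$ be the quotient of $K$ by the normal closure of the image of $M$. Since the words of $M$ are already trivial in $W$, the group $G$ is the pushout of
\[
W\longleftarrow N\longrightarrow L .
\]
So $G=W*_NL$ as soon as $N\to L$ is injective. The group $N$ is infinite, because $W$ is torsion-free and $a\neq1$ by Greendlinger's lemma.

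\subsection{Amalgams of Kazhdan type}

\begin{prop}\label{p_kazhdan}
There is an algorithm that, given a finite presentation of a group $Q$, outputs a finite presentation of a Rips amalgam of Kazhdan type over $Q$.
\end{prop}

\begin{proof}
Let $K$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is non-elementary, hyperbolic and has property (T) \cite{BHV08}. Choose a finite presentation of $K$ in which two generators $a,b$ form a basis of a malnormal quasi-convex free subgroup $F$. Let $\mathcal F$ be the set given by Theorem \ref{t_filling}, and fix $\rho\geq100$ such that all reduced words of $\mathcal F$ have length less than $\rho/2$. These choices do not depend on $Q$.

The words of $\mathcal F$ are Dehn-reduced for $W$, so $M$ is disjoint from $\mathcal F$. By Theorem \ref{t_filling}(1), the group $N$ embeds in $L$ and $L$ is hyperbolic relative to $N$. Hence $G=W*_NL$. By Theorem \ref{t_combination}, the group $G$ is hyperbolic and $W$ is quasi-convex.

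Since $\operatorname{cd}K$ is finite and $\operatorname{cd}N\leq\operatorname{cd}W\leq2$, Theorem \ref{t_filling}(2) shows that $\operatorname{cd}L$ is finite. So $L$ is torsion-free, and so is the amalgam $G$.

Finally, $L$ has property (T) as a quotient of $K$. The group $N$ does not, since it is an infinite subgroup of a $C'(1/6)$ group. Thus $L\neq N$.
\end{proof}

\subsection{Small cancellation amalgams}

\begin{lem}\label{l_K}
There is a group $K$ with property \textup{FA} given by a finite $C'(1/12)$ presentation with generators $y,z,a,b$ such that no relator is a proper power, every relator has length at least $100$, and every relator contains at most one letter from $\{a^{\pm1},b^{\pm1}\}$.
\end{lem}

\begin{proof}
Take $\langle y,z\mid\mathcal R\rangle$ as in Theorem \ref{t_FA}, and an integer $k\geq200$ larger than the length of every relator. Put
\[
u=zy^{k+1}zy^{k+2}\cdots zy^{k+100},\qquad v=zy^{k+101}zy^{k+102}\cdots zy^{k+200},
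\]
and $K=\langle y,z,a,b\mid\mathcal R,\ a^{-1}u,\ b^{-1}v\rangle$. This is another presentation of the same group, so only the condition $C'(1/12)$ needs to be checked. The two new relators have length greater than $100k$.

Each letter $a^{\pm1}$ or $b^{\pm1}$, and each word $(zy^jz)^{\pm1}$, occurs in at most one position in the new relators and their inverses. So a piece between the new relators contains none of these. Its length is at most $2(k+200)+1<100k/12$.

Now consider a piece between a new relator and some $r\in\mathcal R$. Its length is less than $k$, so up to inversion it has the form $y^p$ or $y^pzy^q$. If $y^{\pm p}$ is a subword of $r$ with $p\geq2$, then $y^{\pm(p-1)}$ is a piece of $\mathcal R$, because $r$ is not a proper power. Hence $p<|r|/100+1$, and likewise for $q$. The piece has length less than $|r|/50+3$, which is less than $|r|/12$ since $|r|\geq100$.
\end{proof}

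\begin{prop}\label{p_sc}
There is an algorithm that, given a finite presentation of a group $Q$, outputs a finite $C'(1/12)$ presentation of a Rips amalgam over $Q$.
\end{prop}

\begin{proof}
Use the group $K$ of Lemma \ref{l_K} and $\rho=100$. Call a word in the generators of $W$ a \emph{$W$-word}. A common subword of a $W$-word and a relator of $K$ has length at most $1$. Therefore the presentation of $G$ satisfies $C'(1/12)$. No relator is a proper power, so $G$ is torsion-free and hyperbolic.

Let $p$ be a $W$-word that is geodesic in $W$, and let $q$ be a geodesic word of $G$ equal to $p$ in $G$. We claim that $q$ is a $W$-word and that $p=q$ in $W$. Both words are Dehn-reduced for the presentation of $G$, so Lemma \ref{l_bigon} applies to a reduced diagram for $pq^{-1}$. If a face of this diagram were labelled by a relator $r$ of $K$, we would have
\[
|r|\leq 1+\frac{|r|}2+2\cdot\frac{|r|}{12},
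\]
which is impossible since $|r|\geq100$. So all faces are labelled by relators of $W$. Each edge of $q$ lies on a face or on $p$, and the claim follows.

The claim shows that $W\to G$ is an isometric embedding. In particular $W$ is quasi-convex. The map $N\to G$ is injective and factors through $L$, so $N\to L$ is injective and $G=W*_NL$. The group $L$ has property FA as a quotient of $K$. Finally, the one-letter word $y$ is geodesic in $G$ by Greendlinger's lemma, and it is not a $W$-word. By the claim, $y\notin W$. Hence $L\neq N$.
\end{proof}

\section{Ends of Rips amalgams}\label{s_ends}

In this section, $G=W*_NL$ is a Rips amalgam over $Q$.

\begin{lem}\label{l_oneend}
The group $G$ is one-ended.
\end{lem}

\begin{proof}
Let $G$ act on a tree with finite edge stabilizers. The group $L$ fixes a vertex $v$. Since $N$ is infinite, it fixes no edge, so $v$ is its only fixed vertex. As $W$ normalizes $N$, it also fixes $v$. Hence $G$ fixes $v$. Since $G$ is infinite, Stallings' theorem shows that it is one-ended.
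\end{proof}

\subsection{Finite orbits}

\begin{lem}\label{l_index}
Let $H$ be a quasi-convex subgroup of $G$. If $H\cap N$ has finite index in $N$, then $H\cap W$ has finite index in $W$.
\end{lem}

\begin{proof}
For $w\in W$, the group $wHw^{-1}$ contains $w(H\cap N)w^{-1}$, which is a finite index subgroup of $N$. As $N$ is infinite, any finite family of such conjugates has infinite intersection. By Theorem \ref{t_height}, there are only finitely many cosets $wH$ with $w\in W$. They are in bijection with $W/(H\cap W)$.
\end{proof}

\begin{lem}\label{l_orbits}
Assume that $Q$ has no proper subgroup of finite index. Let $G$ act on a set with quasi-convex stabilizers. Then every finite $N$-orbit is a $W$-orbit.
\end{lem}

\begin{proof}
Let $x$ be a point whose $N$-orbit is finite, and let $H$ be its stabilizer. By Lemma \ref{l_index}, the subgroup $N(H\cap W)$ has finite index in $W$. It contains $N$, so it equals $W$ by the assumption on $Q$. Hence $Wx=N(H\cap W)x=Nx$.
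\end{proof}

\subsection{From finite quotients to relative ends}

\begin{thm}\label{t_criterion}
The following are equivalent:
\begin{enumerate}
\item $Q$ has a proper subgroup of finite index;
\item $G$ splits over a quasi-convex subgroup.
\end{enumerate}
If $G$ is of Kazhdan type, they are also equivalent to:
\begin{enumerate}
\item[(3)] $e(G,H)\geq2$ for some quasi-convex subgroup $H$ of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1), and let $W'$ be the preimage in $W$ of a proper finite index subgroup of $Q$. It is quasi-convex, since it has finite index in $W$. As $N\leq W'$, we have
\begin{equation}\label{e_split}\tag{$\star$}
G=W*_{W'}\left(W'*_NL\right).
\end{equation}
Both factors properly contain $W'$, because $W'\neq W$ and $N\neq L$. This proves (2), and (2) implies (3).

From now on, assume that $Q$ has no proper subgroup of finite index.

Let $G$ act on a tree with quasi-convex edge stabilizers, and let $v$ be a vertex fixed by $L$. Suppose that $wv\neq v$ for some $w\in W$. Since $N$ is normal in $W$, it fixes both $v$ and $wv$. So it fixes the first edge of the segment $[v,wv]$. By Lemma \ref{l_orbits}, applied to the set of edges, $W$ fixes this edge too. Then $W$ fixes $v$, a contradiction. So $W$ and $L$ both fix $v$, and (2) fails.

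Now assume also that $L$ has property (T). Let $H$ be quasi-convex and let $A$ be an almost invariant subset of $G/H$. By Lemma \ref{l_T}, there is an $L$-invariant set $B$ with $A\triangle B$ finite. The set $B$ is still almost invariant under $G$. We claim that it is $W$-invariant.

Let $w\in W$. Both $B$ and $wB$ are $N$-invariant, so $wB\triangle B$ is a finite $N$-invariant set. If it is not empty, it contains a finite $N$-orbit $O$. By Lemma \ref{l_orbits}, we have $wO=O$. Since $B$ is $N$-invariant, $B\cap O$ is either empty or equal to $O$. In both cases,
\[
wB\cap O=w(B\cap O)=B\cap O .
\]
This contradicts $O\subset wB\triangle B$, and proves the claim.

The set $B$ is thus invariant under $G$, so it is empty or equal to $G/H$. Therefore $A$ is finite or has finite complement. This shows that $e(G,H)\leq1$, so (3) fails.
\end{proof}

\subsection{Boundary}

Unlike relative ends, separation of the boundary does not require finite quotients of $Q$.

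\begin{prop}\label{p_boundary}
If $Q$ is non-trivial, there is a locally constant map from $\partial G\setminus\Lambda W$ onto $Q$.
\end{prop}

\begin{proof}
Let $T$ be the Bass--Serre tree of $W*_NL$, and let $v$ and $v'$ be the adjacent vertices with stabilizers $W$ and $L$. The components of $T\setminus\{v\}$ correspond to the edges at $v$, that is, to the elements of $W/N=Q$. For $g\in G\setminus W$, let $\kappa(g)\in Q$ be the component containing $gv$. The map $\kappa$ is equivariant for the left action of $W$.

Take a finite generating set of $G$ contained in $W\cup L$. Let $s$ be a generator, and suppose that $g$ and $gs$ lie outside $W$. If $s\in W$, then $gsv=gv$. If $s\in L$, then $gv$ and $gsv$ are both adjacent to $gv'$, and none of these vertices is $v$. In both cases $\kappa(g)=\kappa(gs)$. So $\kappa$ is constant along the paths of the Cayley graph that avoid $W$.

Let $\xi\in\partial G\setminus\Lambda W$. It has a neighbourhood $U$ in $G\cup\partial G$ that is disjoint from $W$. By hyperbolicity, it has a smaller open neighbourhood $V$ such that every geodesic between points of $V\cap G$ has its vertices in $U$. So $\kappa$ is constant on $V\cap G$. It follows that $\kappa$ extends to a locally constant $W$-equivariant map $\partial G\setminus\Lambda W\to Q$.

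Since $W\neq N\neq L$, the quasi-convex subgroup $W$ has infinite index in $G$. Hence $\partial G\setminus\Lambda W$ is not empty. As $W$ acts transitively on $Q$, the map is onto.
\end{proof}

\section{Applications to group theory}\label{s_application}

\subsection{Decision problems}

\begin{proof}[Proof of Theorem \ref{t_main}]
Given a finite presentation of a group $Q$, Proposition \ref{p_kazhdan} computes a presentation of a Rips amalgam $G$ of Kazhdan type over $Q$. The group $G$ is torsion-free and hyperbolic, and it is one-ended by Lemma \ref{l_oneend}.

If $Q$ has a proper subgroup of finite index, then $G$ splits over a quasi-convex subgroup by Theorem \ref{t_criterion}. If $Q$ is trivial, then $G=L$ has property (T). So an algorithm as in the statement, applied to $G$, would contradict Proposition \ref{p_inseparable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_main}]
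Property (1) implies each of the other four. For (3) and (5) this is recalled in \S\ref{ss_ends}, and for (4) one uses the Bass--Serre tree.

On the other hand, a group with property (T) has none of the five properties. Its finite index subgroups have FA, which excludes (1) and (2). No subgroup has more than one relative end, which excludes (3) and, by \S\ref{ss_ends}, also (5). Property (4) is excluded by \cite{NR97}. An algorithm deciding any one of them would therefore contradict Theorem \ref{t_main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_sc}]
Given a finite presentation of $Q$, let $G$ be the small cancellation group of Proposition \ref{p_sc}. If $Q$ has a proper subgroup of finite index, then $G$ splits over a quasi-convex subgroup. If $Q$ is trivial, then $G=L$ has property FA. We conclude by Proposition \ref{p_inseparable}.
\end{proof}

\subsection{Limit sets and hierarchies}

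\begin{proof}[Proof of Theorem \ref{t_boundary}]
Let $Q$ be Higman's group \cite{Hig51}. It is finitely presented and infinite, and has no proper subgroup of finite index. Let $G$ be a Rips amalgam of Kazhdan type over $Q$. The result follows from Lemma \ref{l_oneend}, Proposition \ref{p_boundary} and Theorem \ref{t_criterion}.
\end{proof}

\begin{lem}\label{l_again}
Let $G=W*_NL$ be a Rips amalgam over $\Z$. Let $H$ be a quasi-convex subgroup that contains a finite index subgroup of $N$ and is not contained in $W$. Then $H$ splits over a quasi-convex subgroup.
\end{lem}

\begin{proof}
By Lemma \ref{l_index}, some $h\in H\cap W$ has a non-zero image $n$ in $W/N=\Z$. Choose $m>|n|$ and let $W'$ be the preimage of $m\Z$ in $W$. Let $T$ be the Bass--Serre tree of the splitting \eqref{e_split}, and let $v$ be the vertex with stabilizer $W$.

As $W'$ is normal in $W$, every edge at $v$ has stabilizer $W'$. Since $h\notin W'$, the vertex $v$ is the only one fixed by $h$. The group $H$ does not fix $v$, so it has no fixed vertex in $T$. Therefore $H$ splits over its intersection with a conjugate of $W'$, and this intersection is quasi-convex.
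\end{proof}

\begin{proof}[Proof of Theorem \ref{t_hierarchy}]
Let $G$ be the Rips amalgam over $\Z$ given by Proposition \ref{p_sc}. Let $\mathcal C$ be the set of quasi-convex subgroups of $G$ that contain a conjugate of $L$. Since $L\cap W=N\neq L$, Lemma \ref{l_again} shows that every member of $\mathcal C$ splits over a quasi-convex subgroup. Since $L$ has FA, every such splitting has a vertex group that contains a conjugate of $L$. This vertex group is quasi-convex, so it belongs to $\mathcal C$. As $G\in\mathcal C$, every quasi-convex hierarchy of $G$ has an infinite branch.

For the second statement, use Proposition \ref{p_kazhdan} instead. Let $\mathcal C$ now be the set of quasi-convex subgroups that contain a conjugate of a finite index subgroup of $L$. This set is closed under passing to finite index subgroups. A finite index subgroup of $L$ is infinite and has property (T). So it has FA, and it is not contained in the $C'(1/6)$ group $W$. The same argument applies.
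\end{proof}

\begin{remark}
Our method leaves two related problems open. The first is to decide whether a hyperbolic group acts \emph{properly} and cocompactly on a $\mathrm{CAT}(0)$ cube complex: the groups of Proposition \ref{p_kazhdan} never do, and those of Proposition \ref{p_sc} always do. The second is to decide whether a hyperbolic group splits over a quasi-convex \emph{free} subgroup.
\end{remark}

\end{document}
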